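# A proof of Wilde's conjecture on zeros of characters and element orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\chi$ be an irreducible character of a finite group $G$. We prove that if $\chi(g)\neq0$, then the order of $g$ divides $|G|/\chi(1)$. This was conjectured by Wilde in 2006. We also prove the stronger form, relative to a normal subgroup, considered by Malle, Navarro and Tiep. Both follow from a generalization of Frobenius' theorem on the solutions of $x^m=1$. The proof does not use the classification of finite simple groups.

## 1. Introduction

Throughout, $G$ is a finite group and $o(g)$ is the order of $g\in G$. Brauer and Nesbitt proved that if $\chi\in\operatorname{Irr}(G)$ and $\chi(g)\ne0$, then every prime divisor of $o(g)$ divides $|G|/\chi(1)$; see [I, Theorem 8.17]. Wilde conjectured that the same holds for $o(g)$ itself.

**Conjecture** ([W, Conjecture 1.1]). *If $\chi\in\operatorname{Irr}(G)$ and $\chi(g)\neq0$, then $o(g)$ divides $|G|/\chi(1)$.*

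### Previous results

Suppose that $\chi(g)\neq 0$. Let $k=o(g)$, and let $k_0$ be the product of the primes dividing $k$. Wilde [W, Theorem 2.1] proved that $kk_0$ divides $(|G|/\chi(1))^2$ and that $k^3$ divides $|G|^3/\chi(1)^2$. He proved the conjecture for solvable groups and observed that it holds for symmetric groups. He also proved its $p$-part when $G$ is $p$-solvable, when $\chi$ has height zero, and when the $p$-block of $\chi$ has abelian defect groups.

In 2026, Malle, Navarro and Tiep [MNT] reduced the conjecture, and a stronger relative form of it, to a statement on nearly simple groups. They verified that statement for alternating, sporadic, Suzuki and small Ree groups, and for groups of Lie type at the defining prime. For $p>5$ they verified its $p$-part except for certain blocks of groups of linear and unitary type. Those blocks, and further cases at $p\le5$, were left open.

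### New results

We prove the conjecture in its relative form for all finite groups.

**Theorem A.** *Let $N\trianglelefteq G$, let $\chi\in\operatorname{Irr}(G)$, and let $\theta$ be an irreducible constituent of $\chi_N$. If $\chi(g)\ne0$, then*
$$o(gN)\quad\text{divides}\quad\frac{|G:N|\,\theta(1)}{\chi(1)}.$$
*In particular, Wilde's conjecture is true.*

This is the conclusion of [MNT, Theorem 2.2], now without any hypothesis. The case $N=Z(G)$ proves the conjecture on nearly simple groups [MNT, Conjecture 2.1]. We deduce Theorem A from the following congruence.

**Theorem B.** *Let $Z\le Z(G)$, let $\chi\in\operatorname{Irr}(G)$, and let $m\geq 1$ be an integer. Then*
$$F(m):=\frac1{\chi(1)}\sum_{\substack{gZ\in G/Z\\ g^m\in Z}}|\chi(g)|^2$$
*is an integer divisible by $\gcd\bigl(m,\ |G:Z|/\chi(1)\bigr)$.*

For $Z=1$ and $\chi=1_G$, this is Frobenius' theorem on the number of solutions of $x^m=1$. For $Z=1$ and $m=|G|/\chi(1)$, it is equivalent to Wilde's conjecture.

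The main step is a new divisibility property of character values. For $g$ of order $k$, follow [W, §5] and let $\operatorname{Aut}^0_G(g)$ be the group of those $r\in(\mathbb Z/k\mathbb Z)^\times$ such that

- $g^r$ is conjugate to $g$, and
- $r\equiv1$ modulo every prime divisor of $k$, and also modulo $4$ if $4\mid k$.

**Theorem C.** *For all $\chi\in\operatorname{Irr}(G)$ and $g\in G$, the number*
$$\frac{|G:C_G(g)|\,\chi(g)^2}{|\operatorname{Aut}^0_G(g)|\,\chi(1)}$$
*is an algebraic integer.*

Wilde conjectured the same statement with $\chi(g)$ in place of $\chi(g)^2$ [W, Conjecture 5.1], and showed that it would imply his conjecture on element orders. We do not prove that stronger integrality statement. The quadratic version is sufficient, and it can be proved by induction.

### The method and its sources

The approach comes from Sambale's work on blocks with defect group $D_{2^n}\times C_{2^m}$ [S, §3], which builds on Brauer [B]. There, generalized decomposition numbers at a $p$-element $u$ are expanded in a cyclotomic integral basis. The Galois action on the coefficients is compared with the fusion of the powers of $u$. The resulting congruences force equality in an inequality that comes from the orthogonality relations. The induction runs through the groups $C_G(w)$ and $C_G(w)/\langle w\rangle$.

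We apply this scheme to a row of the character table of an arbitrary group. In particular, the parity argument of [S, Lemmas 3.1 and 3.2] becomes Lemma 2.1(d) below, and supplies the last factor $2$ when $p=2$.

Two further ideas are due to Wilde [W, §§2, 5]. One is to estimate partial sums of $|\chi|^2$ by Galois traces. The other is to group the classes of a subgroup into Galois orbits. He also identified the automorphisms that $G$ induces on $\langle g\rangle$ as the obstruction to a proof. Theorem 3.1 removes that obstruction.

## 2. Preliminaries

### Cyclotomic fields

Fix a prime $p$ and a valuation $v$ on the algebraic numbers that extends the $p$-adic valuation, with $v(p)=1$ and $v(0)=\infty$. For algebraic numbers, $\alpha\equiv\beta$ without a modulus means $v(\alpha-\beta)>0$. Every root of unity of $p$-power order is $\equiv1$.

Let $E_0$ be the field generated by all roots of unity of order prime to $p$. Then $v(E_0^\times)=\mathbb Z$. Put $\mathcal O_0=\{\alpha\in E_0:v(\alpha)\ge0\}$. Let $E_j$ be obtained from $E_0$ by adjoining the $p^j$-th roots of unity, and let $E=\bigcup_jE_j$.

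Let $\mathbb Z_p$ be the ring of $p$-adic integers. For $\gamma\in\mathbb Z_p^\times$, let $\sigma_\gamma\in\operatorname{Gal}(E/E_0)$ raise each root of unity of $p$-power order to the power $\gamma$. For $j\ge1$ put $\Gamma_j=1+p^j\mathbb Z_p$. The fixed field of $\Gamma_j$ is $E_j$.

**Lemma 2.1.**

(a) *Let $j\ge1$ and let $\zeta$ be a primitive $p^j$-th root of unity. Then $v(E_j^\times)=\frac1{\varphi(p^j)}\mathbb Z$ and $\{\alpha\in E_j:v(\alpha)\ge0\}=\mathcal O_0[\zeta]$.*

(b) *For $\alpha\in E^\times$ and $\gamma\in\mathbb Z_p^\times$ we have $v(\sigma_\gamma\alpha)=v(\alpha)$. If $p=2$, then $\sigma_\gamma(\alpha)/\alpha\equiv1$.*

(c) *Let $1\le i\le j$, $\alpha\in E_j$ and $r\in v(E_i^\times)$. If $v(\alpha)\ge r$, then $v(\operatorname{Tr}_{E_j/E_i}\alpha)\ge r+j-i$.*

(d) *Let $p=2$ and $i\ge2$. Let $\Delta\le\Gamma_1$ satisfy $\Delta\cap\Gamma_2=\Gamma_i\ne\Delta$, and let $\alpha\in E^\times$ be fixed by $\Delta$. Then $v(\alpha)\in2v(E_i^\times)$. If moreover $v(\alpha)>0$, then*
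$$v\Bigl(\sum_{\gamma\in\Gamma_1/\Delta}\sigma_\gamma\alpha\Bigr)\ge i-1 .$$

*Proof.* (a) Put $\pi=1-\zeta$, so that $v(\pi)=1/\varphi(p^j)$. Write $\alpha\in E_j^\times$ as $\sum_{0\le k<\varphi(p^j)}b_k\pi^k$ with $b_k\in E_0$. The nonzero terms have distinct valuations modulo $\mathbb Z$. So $v(\alpha)$ is the least of these valuations, and both assertions follow.

(b) Use the same expansion. We may take $\gamma$ to be a positive integer. Then $\sigma_\gamma(\pi)/\pi=1+\zeta+\dots+\zeta^{\gamma-1}\equiv\gamma$. If $b_k\pi^k$ is the term of least valuation, it follows that $\sigma_\gamma(\alpha)/\alpha\equiv\gamma^k$. This gives both assertions.

(c) After dividing by an element of $E_i$ of valuation $r$, we may assume $r=0$. Then $\alpha\in\mathcal O_0[\zeta]$. The conjugates of $\zeta$ over $E_i$ are the $\zeta\xi$ with $\xi^{p^{j-i}}=1$. Hence the trace of $\zeta^k$ is $0$ or $p^{j-i}\zeta^k$.

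(d) We have $|\Delta:\Gamma_i|=2$. The fixed field of $\Delta$ is therefore a subfield of $E_i$ of degree $2^{i-2}$ over $E_0$. Its value group lies in $2^{-(i-2)}\mathbb Z=2v(E_i^\times)$.

Now suppose $v(\alpha)>0$. Let $\zeta$ have order $2^i$, and write
$$\alpha=\sum_{0\le k<2^{i-1}}\alpha_k\zeta^k,\qquad\alpha_k\in\mathcal O_0 .$$
Choose $\tau\in\Delta\setminus\Gamma_i$. Then $\tau\equiv3\pmod4$ and $\tau^2\in\Gamma_i$. We have $\sigma_\tau\zeta^k=\pm\zeta^{k'}$, where $k\mapsto k'$ is multiplication by $\tau$ modulo $2^{i-1}$. This permutation has order at most $2$, and its only fixed points are $0$ and $2^{i-2}$.

Since $\sigma_\tau$ fixes $\alpha$ and negates $\zeta^{2^{i-2}}$, we have $\alpha_{2^{i-2}}=0$. The other coefficients with $k\neq0$ come in pairs with $\alpha_{k'}=\pm\alpha_k$. Thus
$$0\equiv\alpha\equiv\sum_k\alpha_k\equiv\alpha_0 ,$$
and so $v(\alpha_0)\ge1$. The sum in the statement equals $\frac12\operatorname{Tr}_{E_i/E_0}\alpha=2^{i-2}\alpha_0$. ∎

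### Galois action and fusion

Let $X$ be a finite group, and let $x\in X$ have $p$-part $x_p$ and $p'$-part $x_{p'}$. For $\gamma\in\mathbb Z_p^\times$ put
$$x^{(\gamma)}=x_p^{\gamma}\,x_{p'} .$$
This defines an action of $\mathbb Z_p^\times$ on the set $X$ that commutes with group homomorphisms. We have $\langle x^{(\gamma)}\rangle=\langle x\rangle$, and $\psi(x^{(\gamma)})=\sigma_\gamma\psi(x)$ for every character $\psi$ of $X$.

Put $\varepsilon=1$ if $p$ is odd and $\varepsilon=2$ if $p=2$. Define the groups
$$\begin{aligned}
\Delta_X(x)&=\{\gamma\in\Gamma_1: x^{(\gamma)}\text{ is $X$-conjugate to }x\},\\
R_X(x)&=\{h\in X: x^h=x^{(\gamma)}\text{ for some }\gamma\in\Gamma_1\},\\
R^0_X(x)&=\{h\in X: x^h=x^{(\gamma)}\text{ for some }\gamma\in\Gamma_\varepsilon\}.
\end{aligned}$$
Call $x$ *exceptional in $X$* if $R_X(x)\ne R_X^0(x)$.

The quotient $R_X^0(x)/C_X(x)$ is a $p$-group. Let its order be $p^a$, and let $o(x_p)=p^n$. For $n\geq\varepsilon$ the group $\Gamma_\varepsilon/\Gamma_n$ is cyclic, and its subgroups are the $\Gamma_j/\Gamma_n$ with $\varepsilon\le j\le n$. This gives the following facts.

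**(F1)** If $n<\varepsilon$, then $a=0$. If $n\ge\varepsilon$, then $n-a\ge\varepsilon$ and $\Delta_X(x)\cap\Gamma_\varepsilon=\Gamma_{n-a}$.

**(F2)** The element $x$ is exceptional if and only if $p=2$, $n\ge2$ and $\Delta_X(x)\not\le\Gamma_2$. In that case $|R_X(x):R_X^0(x)|=2$.

**(F3)** If $n\ge1$ and $x$ is not exceptional, then $n-a\geq1$ and $\Delta_X(x)=\Gamma_{n-a}$.

Finally, let $\chi\in\operatorname{Irr}(X)$ and $K=x^X$. In a representation affording $\chi$, the class sum of $K$ acts as the scalar $\omega_\chi(K)=|K|\chi(x)/\chi(1)$. This scalar is an algebraic integer [I, Theorem 3.7].

## 3. The divisibility theorem

**Theorem 3.1.** *Let $Z$ be a central $p$-subgroup of $G$, and write $\bar G=G/Z$. Let $\chi\in\operatorname{Irr}(G)$ and $d=v(|G:Z|/\chi(1))$. Then for every $g\in G$,*
$$d+2v(\chi(g))\ \ge\ v\bigl(|R^0_{\bar G}(\bar g)|\bigr).$$
*The inequality is strict if $\bar g$ is exceptional in $\bar G$.*

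*Proof.* We use induction on $|G:Z|$. We may assume $\chi(g)\ne0$. Write $\chi_Z=\chi(1)\lambda$. After factoring out $\ker\lambda$, we may assume that $\lambda$ is faithful.

Let $K=g^G$. If $x$ and $xz$ both lie in $K$, with $z\in Z$, then $\chi(g)=\lambda(z)\chi(g)$, so $z=1$. Hence $K$ maps bijectively onto the class of $\bar g$, and
$$C_{\bar H}(\bar x)=C_H(x)/Z\qquad\text{whenever } Z\le H\le G\text{ and }x\in K\cap H. \tag{1}$$

Let $R$ and $R^0$ be the preimages in $G$ of $R_{\bar G}(\bar g)$ and $R^0_{\bar G}(\bar g)$. Put
$$u=g_p,\qquad s=g_{p'},\qquad p^n=o(\bar u),\qquad c=v(|C_{\bar G}(\bar g)|),\qquad p^a=|R^0:C_G(g)| .$$
The right-hand side in the theorem is $c+a$.

Let $y=g^{(-1)}=u^{-1}s$. By Lemma 2.1(b), every character of a subgroup containing $g$ has the same valuation at $y$ as at $g$. Consider the algebraic integer
$$S=\sum_{x\in K}\chi(xy)=\omega_\chi(K)\,\chi(y).$$
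By (1), $v(S)=d+2v(\chi(g))-c$. So the theorem is equivalent to the following assertion:
$$v(S)\ge a,\quad\text{with strict inequality if $\bar g$ is exceptional.} \tag{2}$$
Since $u$ commutes with $y$, the function $x\mapsto\chi(xy)$ is constant on the orbits of $\langle u\rangle$ acting on $K$ by conjugation.

**Step 1. The case $a=0$.**

There is nothing to prove unless $\bar g$ is exceptional, so assume that it is. Then $p=2$. Discarding the nontrivial $\langle u\rangle$-orbits gives
$$S\equiv\sum_{x\in K\cap C_G(u)}\chi(u^{-1}xs)\equiv\sum_{x\in K\cap C_G(u)}\chi(xs).$$
The second congruence holds because the $2$-element $u$ commutes with $xs$.

Let $P$ be a Sylow $2$-subgroup of $R$. It normalizes $\langle u\rangle Z$, and hence normalizes $C_G(u)$. It centralizes $\bar s$. Since $s$ is the only element of odd order in $sZ$, it centralizes $s$. Thus $P$ acts on $K\cap C_G(u)$ and preserves $x\mapsto\chi(xs)$.

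Since $|R:C_G(g)|=2$, we have $|P|>|C_G(x)|_2$ for every $x\in K$. So $P$ has no fixed point on $K$. Therefore $S\equiv0$, which proves (2). This step includes the base case $G=Z$.

From now on assume $a\ge1$. By (F1), $n\ge a+\varepsilon$. Put
$$w=u^{p^{n-1}},\qquad T=C_G(w).$$
Then $\bar w$ has order $p$, and $T$ contains $g$ and $Z$.

**Step 2. We have $R^0\le T$, and $R$ normalizes $T$.**

The group $R$ centralizes $\bar w$. Hence it normalizes $\langle w\rangle Z$ and its centralizer $T$.

Let $h\in R^0$. Then $u^h=u^\gamma z$ for some $z\in Z$ and some positive integer $\gamma\equiv1\pmod{p^\varepsilon}$. Put $t=u^{\gamma-1}z$. This is a $p$-element commuting with $u$. We have $u^h=ut$ and $t^h=t^\gamma$. Since $h^{p^a}\in C_G(g)$, it follows that
$$t^{\,1+\gamma+\dots+\gamma^{p^a-1}}=1 .$$
The exponent has valuation exactly $a$, because $\gamma\equiv1\pmod{p^\varepsilon}$. Thus $t^{p^a}=1$. As $a\le n-1$, we get $w^h=wt^{p^{n-1}}=w$.

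Consequently $H=TR$ is a subgroup, and $|H:T|\le|R:R^0|$. Steps 3–5 treat the three possibilities for $T\le H\le G$.

**Step 3. The case $T=G$.**

Here $Z\langle w\rangle$ is a central $p$-subgroup. Let $\tilde G=G/Z\langle w\rangle$, which has order $|\bar G|/p$. The image of $R^0$ in $\tilde G$ is a subgroup of $R^0_{\tilde G}(\tilde g)$. By induction,
$$(d-1)+2v(\chi(g))\ \ge\ v\bigl(|R^0_{\tilde G}(\tilde g)|\bigr)\ \ge\ c+a-1 .$$
Suppose that $\bar g$ is exceptional. Then $p=2$ and $n\ge3$, so $o(\tilde u)=2^{n-1}\ge4$. Since $\Delta_{\bar G}(\bar g)\le\Delta_{\tilde G}(\tilde g)$, the element $\tilde g$ is exceptional by (F2). So the first inequality is strict, as required.

**Step 4. The case $T<H=G$.**

Here $\bar g$ is exceptional, $p=2$ and $|G:T|=2$. Choose $h\in R\setminus T$. Then $w^h=wz_0$ with $1\ne z_0\in Z$. Since $\lambda(z_0)\ne1$, the element $w\in Z(T)$ does not act as a scalar in a representation affording $\chi$. So $\chi_T$ is reducible, and $\chi=\theta^G$ for some $\theta\in\operatorname{Irr}(T)$.

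Write $g^h=g^{(\gamma)}z$ with $\gamma\in\Gamma_1$ and $z\in Z$. Then
$$\chi(g)=\theta(g)+\theta(g^h)=\theta(g)+\lambda(z)\,\sigma_\gamma\theta(g).$$
In particular $\theta(g)\neq0$. By Lemma 2.1(b), $\chi(g)/\theta(g)\equiv1+1\equiv0$.

We have $|T:Z|/\theta(1)=|G:Z|/\chi(1)$ and $R^0\le T$. Induction applied to $T$ therefore gives
$$d+2v(\chi(g))>d+2v(\theta(g))\ge c+a .$$

**Step 5. The case $H<G$.**

No element of $K\setminus H$ commutes with $w$. So every $\langle u\rangle$-orbit on $K\setminus H$ has length divisible by $p^n$. Since $n>a$, it suffices to prove (2) with $S$ replaced by
$$\sum_{x\in K\cap H}\chi(xy)=\sum_{\theta\in\operatorname{Irr}(H)}[\chi_H,\theta]\sum_{L}\omega_\theta(L)\,\theta(y).$$
Here $L$ runs over the $H$-classes contained in $K\cap H$.

Fix an irreducible constituent $\theta$ of $\chi_H$; it lies over $\lambda$. We may assume $\theta(y)\neq0$, or equivalently $\theta(g)\ne0$. Put
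$$\beta(L)=\omega_\theta(L)\,\theta(y).$$
We will split $\sum_L\beta(L)$ into Galois traces and show that each trace satisfies the bound in (2).

*The Galois action.* Let $\Delta=\Delta_{\bar G}(\bar g)$. For $\gamma\in\Delta$, the element $g^{(\gamma)}$ is $R$-conjugate to $gz_\gamma$ for some $z_\gamma\in Z$. Since $Z$ is a central $p$-group, $y^{(\gamma)}$ is then $R$-conjugate to $yz_\gamma^{-1}$. As $R\le H$, we obtain
$$\sigma_\gamma\theta(g)=\lambda(z_\gamma)\,\theta(g),\qquad\sigma_\gamma\theta(y)=\lambda(z_\gamma)^{-1}\theta(y). \tag{3}$$

For $x\in K$ put $\gamma*x=x^{(\gamma)}z_\gamma^{-1}$. This is the unique element of $K$ that maps to $\bar x^{(\gamma)}$. Hence $*$ is an action of $\Delta$ on $K$. It commutes with conjugation and preserves $K\cap H$, so it permutes the classes $L$. We have $\sigma_\gamma\omega_\theta(L)=\lambda(z_\gamma)\,\omega_\theta(\gamma*L)$. Together with (3), this gives
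$$\sigma_\gamma\beta(L)=\beta(\gamma*L). \tag{4}$$

Restrict the action to $\Gamma_{n-a}=\Delta\cap\Gamma_\varepsilon$. Fix a class $L=x^H$, and put
$$c'=v(|C_{\bar H}(\bar x)|),\qquad p^{a'}=|R^0_{\bar H}(\bar x):C_{\bar H}(\bar x)| .$$
Since $x$ is $G$-conjugate to $g$, we have $c'\le c$ and $a'\le a$. By (F1) applied to $\bar x\in\bar H$, the stabilizer of $L$ in $\Gamma_{n-a}$ is $\Gamma_{n-a'}$. By (4), $\beta(L)\in E_{n-a'}$, and the sum of $\beta$ over the orbit of $L$ is
$$\operatorname{Tr}_{E_{n-a'}/E_{n-a}}\beta(L). \tag{5}$$

*The estimate.* Let $e=v(|H:Z|/\theta(1))$. We apply the induction hypothesis to $\theta$ twice, at $g$ and at $x$. Since $R\le H$, the groups $R_{\bar H}(\bar g)$ and $R^0_{\bar H}(\bar g)$ are the same as in $\bar G$. Therefore
$$e+2v(\theta(g))=c+a+\delta,\qquad e+2v(\theta(x))\ge c'+a',$$
where $\delta\ge0$, and $\delta>0$ if $\bar g$ is exceptional. Using (1) and averaging these two relations, we get
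$$\begin{aligned}
v(\beta(L))&=e-c'+v(\theta(x))+v(\theta(g))\\
&\ge\frac{c-c'}2+\frac{a+a'}2+\frac\delta2\ \ge\ a'+\frac\delta2 .
\end{aligned} \tag{6}$$
By Lemma 2.1(c) with $r=a'$, the trace (5) has valuation at least $a'+(a-a')=a$. This proves (2) when $\bar g$ is not exceptional.

Suppose finally that $\bar g$ is exceptional. By (3), $\theta(g)\theta(y)$ is fixed by $\Delta$. Lemma 2.1(d) with $i=n-a\geq2$ shows that
$$2v(\theta(g))=v\bigl(\theta(g)\theta(y)\bigr)\in2v(E_{n-a}^\times).$$
The group $2v(E_{n-a}^\times)$ contains $\mathbb Z$, so it contains $\delta$. By (6), we may therefore apply Lemma 2.1(c) with $r=a'+\delta/2$. The trace (5) then has valuation at least $a+\delta/2>a$. This proves (2) in the remaining case. ∎

**Proof of Theorem C.** The $p$-part of $|\operatorname{Aut}_G^0(g)|$ is $|R_G^0(g):C_G(g)|$. By Theorem 3.1 with $Z=1$, the number in Theorem C has nonnegative valuation. This holds for every $p$ and every choice of $v$, so the number is an algebraic integer. ∎

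**Remark.** For $p=2$, the group $R^0$ in Theorem 3.1 cannot be replaced by $R$. Take $G$ dihedral of order $32$, $Z=1$, $o(g)=16$ and $\chi$ faithful of degree $2$. Then $d+2v(\chi(g))=9/2$, while $|R^0_G(g)|=2^4$ and $|R_G(g)|=2^5$.

## 4. Proof of Theorem B

We first sum the estimate of Theorem 3.1 over a Galois orbit of classes. The resulting bound no longer depends on the fusion.

**Proposition 4.1.** *Let $Z$, $\bar G$, $\chi$ and $d$ be as in Theorem 3.1, and regard $\psi=|\chi|^2$ as a character of $\bar G$. Let $x\in\bar G$ with $o(x_p)=p^n$ and $n\ge1$. Let $\Omega$ be the union of the classes of the elements $x^{(\gamma)}$, $\gamma\in\Gamma_1$. Then*
$$v\Bigl(\frac1{|\bar G|}\sum_{t\in\Omega}\psi(t)\Bigr)\ge n-1-d .$$

*Proof.* Write $x=\bar g$, and put
$$\Delta=\Delta_{\bar G}(x),\qquad c=v(|C_{\bar G}(x)|),\qquad p^a=|R^0_{\bar G}(x):C_{\bar G}(x)|.$$
We may assume $\psi(x)\neq0$. Write $\psi(x)=\chi(g)\chi(g^{-1})=p^{c+a-d}\alpha$.

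The elements $x$ and $x^{-1}$ have the same groups $R_{\bar G}$ and $R^0_{\bar G}$. Theorem 3.1, applied to $g$ and to $g^{-1}$, gives $v(\alpha)\ge0$, and $v(\alpha)>0$ if $x$ is exceptional. The number $\alpha$ is fixed by $\Delta$, and
$$\frac1{|\bar G|}\sum_{t\in\Omega}\psi(t)=\frac{p^{c+a-d}}{|C_{\bar G}(x)|}\sum_{\gamma\in\Gamma_1/\Delta}\sigma_\gamma\alpha .$$
The factor in front has valuation $a-d$. It remains to show that the sum over $\gamma$ has valuation at least $n-a-1$.

If $x$ is not exceptional, that sum is $\operatorname{Tr}_{E_{n-a}/E_1}\alpha$ by (F3), and Lemma 2.1(c) applies with $r=0$. If $x$ is exceptional, then by (F1) and (F2), Lemma 2.1(d) applies with $i=n-a$. ∎

**Proof of Theorem B.** Now $Z$ is an arbitrary central subgroup. Put $f=|G:Z|/\chi(1)$, which is an integer by [I, Theorem 3.12]. Put $\psi=|\chi|^2$. Then $F(m)=fM$, where
$$M=\frac1{|G|}\sum_{g\in G,\ g^m\in Z}\psi(g).$$
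The condition $g^m\in Z$ depends only on $\langle g\rangle$, so $M$ is rational. It therefore suffices to prove, for every prime $p$, that
$$v(M)\ge\min\{0,\ v(m)-d\},\qquad\text{where }d=v(f). \tag{7}$$

Let $Z_0$ be the Sylow $p$-subgroup of $Z$, and let $X=G/Z_0$. Then $d=v(|X|/\chi(1))$, and $Z/Z_0$ is a $p'$-group. Define
$$Y=\{x\in X:(x_{p'})^m\in Z/Z_0\},\qquad Y'=\{x\in Y:(x_p)^m\ne1\}.$$
An element $x\in X$ satisfies $x^m\in Z/Z_0$ exactly when $x\in Y\setminus Y'$. Thus
$$M=\frac1{|X|}\sum_{x\in Y}\psi(x)-\frac1{|X|}\sum_{x\in Y'}\psi(x). \tag{8}$$

Let $\xi$ be the class function equal to $|X|_{p'}$ on $Y$ and to $0$ elsewhere. We claim that $\xi$ is a generalized character. By Brauer's characterization of characters [I, Theorem 8.4], it suffices to check this on each nilpotent subgroup $P\times Q$, where $P$ is a $p$-group and $Q$ is a $p'$-group. The restriction of $\xi$ is $1_P\times\xi_Q$. For $\mu\in\operatorname{Irr}(Q)$, the number
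$$[\xi_Q,\mu]=\frac{|X|_{p'}}{|Q|}\sum_{x\in Y\cap Q}\mu(x^{-1})$$
is an algebraic integer. It is also rational, because membership of $x$ in $Y$ depends only on $\langle x\rangle$. This proves the claim.

The first term of (8) equals $[\psi,\xi]/|X|_{p'}$, so it has valuation at least $0$.

The set $Y'$ is stable under conjugation and under $\Gamma_1$. It is therefore a disjoint union of sets $\Omega$ as in Proposition 4.1, each with $n\ge v(m)+1$. By that proposition, applied with the central $p$-subgroup $Z_0$, the second term of (8) has valuation at least $v(m)-d$. This proves (7). ∎

## 5. Proof of Theorem A

**The central case.** Suppose first that $N=Z$ is central. Then $\theta(1)=1$. Put $f=|G:Z|/\chi(1)$. By Theorem B, $F(f)$ is a multiple of $f$. It is positive, because the identity coset contributes $\chi(1)$. By the first orthogonality relation,
$$f\ \le\ F(f)\ \le\ \frac1{\chi(1)}\sum_{gZ\in G/Z}|\chi(g)|^2\ =\ f .$$
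So equality holds throughout, and $\chi(g)=0$ whenever $g^f\notin Z$. This is Theorem A for central $N$. The case $N=1$ is Wilde's conjecture.

**The general case.** We use the standard reduction to a central extension, as in [MNT, §2].

Let $G_\theta$ be the inertia group of $\theta$. By the Clifford correspondence [I, Theorem 6.11], $\chi=\eta^G$ for some $\eta\in\operatorname{Irr}(G_\theta)$ lying over $\theta$. Since $\chi(g)\ne0$, the character $\eta$ is nonzero at some conjugate of $g$ lying in $G_\theta$. Moreover $|G_\theta:N|/\eta(1)=|G:N|/\chi(1)$. So we may assume that $\theta$ is $G$-invariant.

By Clifford's theorem [CR, Theorem 51.7], $\chi$ is then afforded by a representation of the form $x\mapsto\mathcal P(x)\otimes\mathcal Q(xN)$. Here $\mathcal P$ is a projective representation of $G$ of degree $\theta(1)$, and $\mathcal Q$ is an irreducible projective representation of $G/N$. Since $\chi(g)\ne0$, the matrix $\mathcal Q(gN)$ has nonzero trace.

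By Schur's theorem [I, Theorem 11.17], there is a finite group $G^*$ with a central subgroup $Z^*$ such that $G^*/Z^*\cong G/N$ and $\mathcal Q$ lifts, up to scalars, to an ordinary irreducible representation of $G^*$. The character of this representation has degree $\chi(1)/\theta(1)$, and it is nonzero on the preimages of $gN$. The central case now shows that $o(gN)$ divides $|G:N|\,\theta(1)/\chi(1)$. ∎

We end with the consequence for generalized decomposition numbers. The defect $d(\chi)$ of $\chi$ is defined by $p^{d(\chi)}=(|G|/\chi(1))_p$.

**Corollary 5.1.** *Let $\chi\in\operatorname{Irr}(G)$, and let $u$ be a $p$-element with $o(u)>p^{d(\chi)}$. Then $d^u_{\chi\phi}=0$ for all $\phi\in\operatorname{IBr}(C_G(u))$.*

*Proof.* By Theorem A, $\sum_\phi d^u_{\chi\phi}\,\phi(s)=\chi(us)=0$ for all $p$-regular $s\in C_G(u)$. The irreducible Brauer characters are linearly independent. ∎

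This vanishing goes beyond the usual vanishing outside defect groups. The exponent of a defect group of the block of $\chi$ is not bounded by any function of $d(\chi)$, as an example in [MNT, §3] shows.
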